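\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bt}{\mathbf t}

\begin{document}

\title[The converse of Kleiner's theorem]{A counterexample to the converse of Kleiner's theorem for harmonic and ancient caloric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

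\begin{abstract}
Meyerovitch and Yadin conjectured that a finitely generated group is virtually nilpotent as soon as its harmonic functions of growth degree at most $k$ form a finite-dimensional space for one $k\ge1$. We disprove this conjecture. We construct a two-generator group of superpolynomial growth on which the harmonic functions, and also the ancient caloric functions, of growth degree at most $k$ form a space of dimension two, for $k=1$ and for an interval of exponents $k>1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a manifold or a weighted graph with a base point $x_0$. We write $\cH_k(X)$ for the space of harmonic functions that are $O((1+d(x,x_0))^k)$. We write $\cP_k(X)$ for the space of solutions $u(x,s)$, $s\le0$, of the heat equation that are $O((1+d(x,x_0)+\sqrt{|s|})^k)$.

Colding and Minicozzi \cite{CM97} proved Yau's conjecture that $\cH_k$ is finite-dimensional under nonnegative Ricci curvature. Bounds for $\cP_k$ were obtained by Lin and Zhang \cite{LZ} and by Colding and Minicozzi \cite{CM21}. Hua \cite{Hua} showed that $\dim\cP_{2k}\le(k+1)\dim\cH_{2k}$ on graphs of polynomial volume growth. For Cayley graphs, Kleiner \cite{Kl} proved that polynomial volume growth implies $\dim\cH_k<\infty$, and he deduced Gromov's theorem \cite{Gro} that such groups are virtually nilpotent. So on a group of polynomial growth all the spaces $\cH_k$ and $\cP_k$ are finite-dimensional.

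It is natural to ask whether the volume hypothesis is necessary.

\begin{conj}[{\cite[Conjecture 1.1, (4)$\Rightarrow$(1)]{MY}}]\label{conj}
Let $G$ be a group with a symmetric, finitely supported, generating probability measure. If $\dim\cH_k(G)<\infty$ for some $k\ge1$, then $G$ is virtually nilpotent.
\end{conj}

Meyerovitch and Yadin \cite{MY} proved this for virtually solvable groups and for linear groups. Perl and Yadin \cite{PY} proved the analogue for connected locally compact groups. Meyerovitch, Perl, Tointon and Yadin \cite{MPTY} showed that a finite-dimensional $\cH_k(G)$ consists of virtual polynomials. Tointon \cite{To} characterized the groups on which the space of all harmonic functions is finite-dimensional.

We consider groups with two generators $a,t$, word length $|\cdot|$, and Laplacian
\[
\Delta u(g)=\tfrac14\big(u(ga)+u(ga^{-1})+u(gt)+u(gt^{-1})\big)-u(g).
\]
Our main result shows that Conjecture \ref{conj} is false.

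\begin{thm}\label{main}
There is a group $G=\langle a,t\rangle$ which is not virtually nilpotent, and a homomorphism $\chi:G\to\Z$ with $\chi(a)=1$ and $\chi(t)=0$, such that
\[
\cP_k(G)=\cH_k(G)=\operatorname{span}\{1,\chi\}\qquad\text{for all }1\le k\le 1+10^{-4}.
\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item By Gromov's theorem $G$ has superpolynomial growth. Yet in these degrees it has the same harmonic and ancient caloric functions as $\Z$.
\item The theorem covers a range of superlinear growth rates, and no bound on the gradient is assumed.
\item The number $10^{-4}$ is not optimized. We do not settle the case $k\ge2$ of the conjecture, nor whether $\dim\cH_k(G)<\infty$ for \emph{all} $k$ forces polynomial growth.
\end{enumerate}
\end{rem}

The group is a limit of subgroups of wreath products, each acting on a periodic graph with integer lamps. In these graphs a current has to run along a long cycle of $a$-edges, and it leaves the cycle through $m$ parallel paths. Its density on $t$-edges is therefore about $m$ times smaller than the slope it creates along the cycle. To transfer this estimate from the graph to the group, we split a harmonic function on the group into a sum of many functions on the graph. We then find short words that detect many of the summands at once. In the limit every $u\in\cH_k$ satisfies $u(gt)=u(g)$, and a second, simpler step shows that $u$ is affine in $\chi$.

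Several ingredients come from earlier work. Passing to a limit of groups that share longer and longer relations goes back to Grigorchuk \cite{Gri}; covers of lamplighter groups are used in this way in \cite{OOS}. Amir and Kozma \cite{AK} control harmonic functions by designing Schreier graphs. The use of binomial differences in a lamp coordinate follows \cite{BDKY2}.

Section \ref{s2} describes one step of the construction, and Section \ref{s3} estimates word lengths. Section \ref{s4} decomposes harmonic functions, and Section \ref{s5} proves the estimate on the graph. Theorem \ref{main} is proved for $\cH_k$ in Section \ref{s6} and for $\cP_k$ in the Appendix.

Since $\cH_k$ increases with $k$, we fix $k=1+10^{-4}$ and put $\|u\|=\sup_g|u(g)|(1+|g|)^{-k}$. The letters $c,C$ denote positive constants whose values may vary.

\section{Groups acting on periodic graphs}\label{s2}

Let $F$ be the free group on $a,t$, and let $\chi$ be the exponent sum of $a$. All actions of $F$ are on the right. An $F$-set is a $4$-regular multigraph with Laplacian $\Delta$. We write $P=I+\frac12\Delta$ and let $X_s$ be the corresponding lazy walk. Let $\Z^{(\Z)}$ be the group of finitely supported \emph{lamp configurations}, with basis $(\delta_i)$.

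\begin{defi}
A \emph{chain} consists of a finite set $\Omega$, a transitive action of $F$ on $Y=\Z\times\Omega$ commuting with the shift $\tau$, an integer $q\ge1$, and a function $r:\Omega\to\{0,\dots,q-1\}$, subject to (C1)--(C3) below. Put $\beta(i,\omega)=(q-r(\omega))\delta_i+r(\omega)\delta_{i+1}$. The group $F$ acts on $\hat Y=\{(y,f)\in Y\times\Z^{(\Z)}:q\mid\sum f_i\}$ by
\[
(y,f)a=(ya,f+\beta(y)),\qquad (y,f)t=(yt,f).
\]
If $((0,\omega),0)w=((j,\omega'),f)$, we write $c(\omega,w)=f\tau^j\in\Z\wr\Z$. We require:
\begin{itemize}
\item[(C1)] $\beta(ya)=\beta(y)$ for all $y$.
\item[(C2)] $a$ fixes a point $\omega_0$ with $r=0$ and, if $q>1$, a point with $r=1$.
\item[(C3)] There are words $w_1,w_2$ acting trivially on $\Omega$ with $c(\omega_0,w_1)=\tau^2$ and $c(\omega_0,w_2)=2\delta_0-2\delta_1$. For at most one other $\omega$ the two values are $\tau^{-2}$ and $2\delta_0-2\delta_{-1}$. For all remaining $\omega$ they are trivial.
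\end{itemize}
We denote by $G_Y$ the image of $F$ in $\operatorname{Sym}(\hat Y)$.
\end{defi}

For example, $Y=\Z$ with $ya=y$, $yt=y+1$ and $q=1$ is a chain, with $G_Y=\Z\wr\Z$.

By (C1), each $f_i$ is a harmonic function on $\hat Y$. The elements $c(\omega_0,w)$ with $w$ fixing $\omega_0$ form a group. By (C2) it contains all $q\delta_i$ and all $\delta_{i+1}-\delta_i$, and it surjects onto $\langle\tau\rangle$. Hence it contains every $f\tau^j$ with $q\mid\sum f_i$, and $\hat Y$ is connected. Fix words $w_3,w_4$ that fix $\omega_0$ and have the values $\tau$ and $(q-1)\delta_{-1}+\delta_0$. Fix also words carrying $\omega_0$ to each $\omega\in\Omega$.

Let $Z$ be a set with permutations $\ba,\bt$, and put $\ba_i=\bt^i\ba\bt^{-i}$. We let $F$ act on $Z\times\Omega$ by
\[
(z,\omega)a=\big(z\ba_0^{q-r(\omega)}\ba_1^{r(\omega)},\omega a\big),\qquad (z,\omega)t=(z\bt^j,\omega')\quad\text{if }(0,\omega)t=(j,\omega').
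\]
The sets $Z\times\{\omega\}$ are called \emph{blocks}. Suppose that $\ba_i$ and $\ba_j$ commute for $|i-j|\le M$, where $M$ is large in terms of $|w|$. Then
\begin{equation}\label{subst}
w\text{ acts on the block }\omega\text{ as }\Big(\prod_i\ba_i^{f_i}\Big)\bt^j,\qquad\text{where }c(\omega,w)=f\tau^j.
\end{equation}

Given a chain $Y$ and a radius $R$, we now build a new chain depending on integers $m\ge m_0$ and $\ell\ge1$. Take $M$ so large that \eqref{subst} applies to all words of length at most $R$ and to all the words fixed above. Take an odd $d>10M$ and an integer $B>100d$. From now on constants may depend on $Y$ and $B$, but not on $m$ or $\ell$. Put
\[
L=m^4,\qquad n=m^5,\qquad K=n^{101},\qquad N=qK^2.
\]
Let $\D$ be the infinite dihedral group generated by $\rho_0:i\mapsto-i$ and $\rho_1:i\mapsto1-i$.

\smallskip
\emph{The graph $\cX$.} For each $i\in\Z$ take an oriented cycle $\Z/2N$, called \emph{pipe $i$}, and a torus $(\Z/2n)^{100}$, called \emph{tank $i$}, which lies between pipes $i$ and $i+1$. The first coordinate divides each tank into two slabs of thickness $n$. From the vertices $m,2m,\dots,m^2$ of pipe $0$ (the \emph{window}) draw disjoint paths of length $L$. They end at $m$ consecutive vertices of a line in the middle layer of one slab of tank $0$ (the \emph{entrances}).

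We let $\D$ act freely, so that $\rho_0$ rotates pipe $0$ by $N$ and $\rho_1$ translates tank $0$ by $n$ in the first coordinate. The other paths are the images of these under $\D$. The vertices of pipe $i$, of its paths, and of the slabs they enter have \emph{type} $i$.

\smallskip
\emph{The set $Z$.} All choices below are $\D$-equivariant, and periodic along the pipes and paths. Replace each vertex of $\cX$ by a $\bt$-cycle of length $202B\ell$, called a \emph{loop}, carrying $202$ equally spaced \emph{ports}. For each pipe, $\ba$ permutes the first ports of its loops cyclically. For each edge outside the pipes, $\ba$ transposes a port at one end with a port at the other end. No port is used twice.

To one vertex of each slab we attach a \emph{gadget} of the same type. It consists of seven loops whose lengths are distinct fixed primes larger than $B$. On their positions $0$, $d$ and $4d$, the map $\ba$ permutes the seven loops by $(1\,2\,3)$, $(3\,4\,5)$ and $(3\,6\,7)$ respectively. Position $\lfloor B/2\rfloor$ of the first loop is transposed with a free port of the chosen vertex. All these positions also count as ports, and $\ba$ fixes every other point.

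\smallskip
\emph{The weights.} Put $b=\ell\delta_i$ on the loops of type $i$, with one exception. If a tank edge joins $v$ to $v+e_1$ and their types differ, give the port at $v$ the weight of $v+e_1$, and interpolate on both sides of this port along the loop of $v$. We do this so that $b$ is constant within distance $B/3$ of every port, and $b(z\bt)-b(z)$ is $0$ or $\pm(\delta_{i+1}-\delta_i)$.

Extend $\ba,\bt$ to $Z\times\Z^{(\Z)}$ by $(z,f)\ba=(z\ba,f+b(z))$ and $(z,f)\bt=(z\bt,f)$. Ports are more than $M$ apart, and $b$ has one constant value near all the ports of an $\ba$-cycle. Hence the extended $\ba_i,\ba_j$ commute for $|i-j|\le M$. The resulting action of $F$ is the action with lamps on
\[
Y'=Z\times\Omega,\qquad \beta'(z,\omega)=(q-r(\omega))\,b(z)+r(\omega)\,b(z\bt).
\]
This weight has total $q\ell$ and is $a$-invariant. The words $w_3,w_4$ show that $Y'$ is connected, and that for $\ell=1$ it is roughly isometric to $\cX$ with uniform constants. Write $Y'=\Z\times\Omega'$, where the first coordinate is the least index in the support of $\beta'$. Then (C1) holds, and (C2) holds at the beginning of an interpolation zone. We verify (C3) in Section \ref{s3}.

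Put $S=\hat Y'$ and $H=G_{Y'}$. The points of $S$ are called \emph{states}.

\begin{lemma}\label{control}
Every relation of $G_Y$ of length at most $R$ holds in $H$. Moreover, $H$ contains an element $\kappa$ of bounded length with the following action. In the block $\omega_0$ it permutes cyclically the positions $0$ of three loops of each gadget, one of them the third loop, without changing the lamps. It fixes all other states.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{subst}. For the second, put $\mu_j=w_1^jw_2w_1^{-j}$. It acts as $\ba_{2j}^2\ba_{2j+1}^{-2}$ on the block $\omega_0$, as $\ba_{-2j}^2\ba_{-2j-1}^{-2}$ on at most one other block, and trivially on the rest. Let
\[
\kappa=\big[[\mu_0,\mu_{(d-1)/2}],\mu_{2d}\big].
\]
The inner commutator acts nontrivially only where it meets two ports at a distance between $d-2$ and $d$. In the block $\omega_0$ this happens only at position $0$ of a gadget. There it is a commutator of two $3$-cycles sharing only the point $3$, hence a $3$-cycle in $\{1,\dots,5\}$ that moves $3$. At this position $\mu_{2d}$ acts as $(3\,6\,7)^2$, so $\kappa$ is again a $3$-cycle moving $3$.

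In the exceptional block the inner commutator is supported at position $d$. There $\mu_{2d}$ meets no port, so $\kappa$ is trivial. The lamp increments cancel because $b$ is constant near the ports.
\end{proof}

\section{Word lengths}\label{s3}

The group $\Lambda=\{f:q\ell\mid\sum f_i\}\rtimes\D$ acts freely on $S$ from the left and commutes with $F$. Its finitely many orbits are called \emph{markers}. We identify each marker with a representative $z$ that has $f=0$ and lies over one of the following: the half of pipe $0$ centered at the window, the paths leaving this window, or the slab they enter together with its gadget.

The \emph{level} of a state is $\chi(y,f)=\sum f_i/q\ell$, so that $\chi(pg)=\chi(p)+\chi(g)$. Put $\sigma_i=q\ell\delta_i$, $\nu=\delta_1-\delta_0$, and
\[
\Lambda^0=\Big\{f:\sum f_i=0\Big\}\rtimes\D,\qquad
\Gamma=[\Lambda^0,\Lambda^0]=\Big\{f:\sum f_i=0,\ \sum if_i\in2\Z\Big\}\rtimes\langle\tau^2\rangle.
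\]
The group $\Gamma$ is normal in $\Lambda$ and has index $8$ in $\Lambda^0$.

A permutation of finitely many states in distinct markers extends $\Lambda$-equivariantly to $S$, as the identity on the other markers. We always extend in this way. For $\gamma\in\Lambda$, let $\gamma^{(p)}$ be the equivariant map that sends $p$ to $\gamma p$ and is the identity on the other markers. States are \emph{compatible} if they lie in the same block and have the same level.

Fix an arc $I$ of ten points in the middle of the long port-free part of the third loop of the gadget in the chosen slab. The \emph{core} consists of the states over $I$ with $f\in\Z\sigma_0$. Let $d(p)$ be the distance from $p$ to the core. Suppose that $y$ lies over a vertex at distance at most $r\le 3N/4$ from tank $0$, that $f$ is supported in $\{0,1\}$, and that $|f_1|\le1$. Then
\begin{equation}\label{dist}
d(y,f)\le C\ell(r+n).
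\end{equation}
Indeed, we travel by $w_3$ and $w_4$, and correct the lamps at $a$-fixed positions as in (C2).

\begin{lemma}\label{cycles}
\begin{enumerate}
\item[(i)] An even permutation of $j$ compatible states in distinct markers, all with $d\le r$, belongs to $H$ and has length at most $Cj(1+r)$.
\item[(ii)] If $p,o$ are compatible states in distinct markers and $\gamma\in\Lambda^0$, then $\gamma^{(p)}(\gamma^{-1})^{(o)}$ belongs to $H$. Its length is at most $C(1+d(p)+d(o)+d(\gamma p))$.
\item[(iii)] $\gamma^{(p)}\in H$ for all $\gamma\in\Gamma$ and $p\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three loops in Lemma \ref{control} have coprime lengths. So the conjugates of $\kappa$ by powers of $w_3$ generate the alternating group of their union. Conjugating by bounded words, we obtain in every block and on every level all even permutations of the states with $f\in\Z\sigma_0$ over an arc $I'\supset I$. They have bounded length. We take $I'$ so long that one step from the core stays over $I'$.

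Let $\lambda(p)$ be the largest length of a $3$-cycle $(o\,o'\,p)$, where $o,o'$ are core states compatible with $p$ and the three markers are distinct. It is bounded on the core. Let $s$ be a generator. Conjugating $(o\,o'\,p)$ by $s$ gives $(os\ o's\ ps)$. Conjugate further by an even permutation over $I'$ that fixes the marker of $ps$ and takes $os,o's$ to two prescribed core states. This shows $\lambda(ps)\le\lambda(p)+C$, and hence $\lambda(p)\le C(1+d(p))$.

Any $3$-cycle of compatible states is a product of boundedly many cycles of this form, and (i) follows. Part (ii) follows from the identity
\begin{equation}\label{pair}
(o\ o'\ p)^{-1}(o\ o'\ \gamma p)=\gamma^{(p)}(\gamma^{-1})^{(o)}.
\end{equation}
The commutator of two elements as in (ii), with the same $p$ and different $o$, is $[\gamma,\gamma']^{(p)}$. This proves (iii).
\end{proof}

Let $p$ be a state with $f=0$ over an $a$-fixed position of weight $\sigma_0$. The elements $(\tau^2)^{(p)}$ and $(2\delta_0-2\delta_1)^{(p)}$ give (C3), and the exceptional point comes from $\rho_0p$. So $Y'$ is a chain. Since $H$ contains $\Gamma$, it is not virtually nilpotent.

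\medskip
\emph{From here to the end of Section \ref{s5} we take $\ell=1$.} We write $A\lesssim A'$ if $A\le C_\epsilon N^\epsilon A'$ for every $\epsilon>0$. For a state $(y,f)$, let $W(y,f)$ be the least integer $w\ge1$ such that the type of $y$ and the support of $f$ lie in $[-w,w]$, and $\max|f_i|\le wN$. Define $W$ on $\Lambda$ in the same way, using the image of $0$ under the dihedral part in place of the type.

A \emph{bunch} is a set $\cA$ of at most $K$ markers with the following property: for some $g$ with $|g|\le CN$, the states $zg$, $z\in\cA$, are compatible and satisfy $d(zg)\le CK$. We call a position \emph{near} if it lies over a tank, over a path, or within distance $n$ of a window. By \eqref{dist}, the near markers in one block form a bunch.

Now consider the markers over a segment of at most $n$ consecutive loops of the pipe that are not near. Those with a given block and a given position on the loop also form a bunch. Indeed, a bounded word takes them to first ports in the block $\omega_0$, and a power of $a$ then takes them to the window.

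\begin{lemma}\label{bunch}
Let $\cA$ be a bunch, and let $\gamma_z\in\Lambda^0$ with $W(\gamma_z)\le w$ for $z\in\cA$.
\begin{enumerate}
\item[(i)] There are states $p_z$ with $f=0$, at first ports of pipe $0$ in the block $\omega_0$, and an element $g$ with $|g|\lesssim Nw^C$, such that $zg=\gamma_zp_z$ for all $z\in\cA$.
\item[(ii)] If all $\gamma_z$ lie in $\Gamma$, then $\big|\prod_{z\in\cA}\gamma_z^{(z)}\big|\lesssim Nw^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $O(K)$ loops of pipe $0$ next to the window, choose states with $f=0$ in the block $\omega_0$, all in distinct markers: $p_z$ at first ports, and $p_z',o_z,o_z'$ at $a$-fixed positions. By Lemma \ref{cycles}(i), rearranging $O(K)$ compatible states with $d\le CK$ costs $CK^2\le CN$.

Start with the element in the definition of a bunch and pass to the block $\omega_0$. Move the states to $a$-fixed positions of type $0$, return to level $0$ by a power of $a$, and rearrange once more. This gives $g_0$ with $|g_0|\le CN$ and $zg_0=p_z$. We may therefore work with the states $p_z$.

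We have
\[
o_za^j=\sigma_0^jo_z,\qquad (\rho_1p'_z)a^j=\sigma_1^j\rho_1p'_z,\qquad p_za^{N/q}=\sigma_0^{N/q}\rho_0p_z,
\]
and $o_z'$ behaves like $o_z$. Let $\cA'\subset\cA$. Conjugation by $a^j$ turns $\prod_{\cA'}(o_z\ o'_z\ \rho_1p'_z)$ into $\prod_{\cA'}(o_z\ o'_z\ \nu^{qj}\rho_1p'_z)$. Conjugation by $a^{N/q}$ turns $\prod_{\cA'}(o_z\ o'_z\ p_z)$ into $\prod_{\cA'}(o_z\ o'_z\ \rho_0p_z)$. Using \eqref{pair} and a rearrangement, we conclude that
\begin{equation}\label{batch}
\Big|\prod_{z\in\cA'}\gamma^{(p_z)}(\gamma^{-1})^{(o_z)}\Big|\le CN
\end{equation}
for $\gamma=\rho_0$ and for $\gamma=\nu^{qj}$ with $|j|\le N$. For $\gamma=\rho_1$ and $\gamma=\nu^{\pm1}$, the bound \eqref{batch} follows from Lemma \ref{cycles}(ii) and \eqref{dist}.

By binary expansion, there is one sequence of $Cw^C\log N$ such factors $\gamma$ of which every $\gamma_z$ is a subproduct. We obtain an element of length $\lesssim Nw^C$ that acts as $\gamma_z$ on each $p_z$ and otherwise only on the markers $o_z$. This proves (i).

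We may equally use $o'_z$ in place of $o_z$, and take commutators as in Lemma \ref{cycles}(iii). Each $\gamma_z\in\Gamma$ is a product $[\tau,f][\r_1,\nu^i][\rho_1,\tau^j]$ with entries of size $W\le Cw^C$. This gives (ii).
\end{proof}

\section{Decomposition of harmonic functions}\label{s4}

We use Carne's bound \cite{Ca}: on any $F$-set,
\[
P^s(p,p')\le2\exp\big(-\operatorname{dist}(p,p')^2/2s\big).
\]
For an automorphism $\sigma$ of an $F$-set put $\partial_\sigma v(p)=v(\sigma p)-v(p)$. On $H$ the automorphisms are the left translations.

Let $\sigma$ be an automorphism, fix $s_0$, and run the walk in rounds of $s_0$ steps. Suppose that a round starts at a point $p$ with $\operatorname{dist}(p,\sigma p)\le s_0$. Then, with a fixed positive probability, we may realize the round by a fair \emph{toss} between $p$ and $\sigma p$. We make these choices invariantly under $\sigma$. The same can be done for two commuting automorphisms at once.

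\begin{lemma}\label{smooth}
Let $T$ be the number of tosses up to time $s$. For every function $v$ and every $h\ge1$,
\[
\partial_\sigma^hP^sv(p)=\E_p\big[\Xi\,v(\sigma^\iota X_s)\big],
\]
where the random variables $\iota,\Xi$ satisfy $0\le\iota\le h$ and $\E[|\Xi|^\alpha\mid T]\le C_{h,\alpha}(1+T)^{-\alpha h/2}$ for $\alpha\ge1$. For two commuting automorphisms the analogous formula holds, with the product of the two bounds.
\end{lemma}

\begin{proof}
Condition on everything except the outcomes of the tosses. Then $X_s=\sigma^{B_T}X'$, where $B_T$ is binomial with parameters $T$ and $\frac12$. We have
\[
\E[\phi(B_T+1)-\phi(B_T)]=\frac{2}{T+1}\E\big[(2B_{T+1}-T-1)\phi(B_{T+1})\big].
\]
Divide the tosses into $h$ nearly equal groups and apply this identity once to each group.
\end{proof}

In particular, we have the following fact.

\smallskip
$(*)$ \emph{If $\operatorname{dist}(p,\sigma p)$ is bounded and $v$ is harmonic of polynomial growth, then $\partial_\sigma^hv=0$ for large $h$. If moreover $\sigma$ has finite order, then $\partial_\sigma v=0$.}

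\begin{prop}\label{single}
Let $u\in\cH_k(H)$, let $z$ be a marker, and let $\gamma\in\Gamma^{(z)}$. Then $\partial_\gamma u(g)$ depends only on the state $zg$.
\end{prop}

\begin{proof}
In this proof constants may depend on $m$.

\emph{Step 1.} Let $\epsilon>0$. Outside an event of superpolynomially small probability, up to time $s$ every marker moves at most $s^{1/2+\epsilon}$ in $Y'$, and its lamps are $O(s)$. This confines $X_s$ to a set of at most $\exp(s^{1/2+2\epsilon})$ elements of $H$. By Carne's bound, $|X_s|\le s^{3/4+2\epsilon}$ outside an event of the same kind. Also, the entropy $\mathsf H_s$ of $X_s$ is $O(s^{1/2+2\epsilon})$.

We recall the entropy argument of \cite{EK,BDKY1}. For a generator $x$, Pinsker's inequality and the monotonicity of entropy increments give
\[
\|P^s(x,\cdot)-P^{s+1}(e,\cdot)\|_1^2\le C(\mathsf H_{s+1}-\mathsf H_s)\le C\mathsf H_s/s.
\]
Hence harmonic functions on $H$ of growth degree less than $1/3$ are constant.

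Suppose that $v\in\cH_k(H)$ and $\partial_\gamma^hv=0$. Then $v(\gamma^jg)$ is a polynomial in $j$, and it is affine since $k<2$. Taking $j=|g|+1$, we see that $\partial_\gamma v$ has growth degree at most $k-1$. So $\partial_\gamma v$ is constant. We deduce that for commuting $\gamma,\gamma'$,
\begin{equation}\label{reduce}
\partial_\gamma^h\partial_{\gamma'}^hu=0\quad\Longrightarrow\quad\partial_\gamma\partial_{\gamma'}u=0.
\end{equation}
Indeed, $\partial_\gamma\partial^h_{\gamma'}u$ is constant, so $\partial_{\gamma'}^{h+1}\partial_\gamma u=0$, so $\partial_\gamma\partial_{\gamma'}u$ is a constant. This constant vanishes because $u(\gamma^j\gamma'^j)-u(\gamma^j)-u(\gamma'^j)=o(j^2)$.

\emph{Step 2.} Let $z\ne z'$, and let $\lambda\in\Gamma^{(z)}$ and $\lambda'\in\Gamma^{(z')}$ be pure lamp elements. The conjugate $g^{-1}\lambda g$ depends only on the position of $zg$ in $Y'$. So we can toss for $\lambda$ whenever this position lies in a fixed finite set, and likewise for $\lambda'$.

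The pair of positions performs a walk on a connected $\Z^2$-periodic graph, and it satisfies the invariance principle with nondegenerate covariance. By Lemma \ref{cycles}(ii), reflecting the first position alone is a symmetry of this graph. So the two limiting Brownian motions are independent.

Such a pair goes from the box of size $r$ to the boundary of the box of size $Ar$ without crossing an axis with probability $O(A^{-2})$. After a crossing, the walk makes at least $r^{1/2}$ tosses in the next $r^{3/2}$ steps, with probability tending to $1$. Thus for large $r$ the walk passes from scale $r$ to scale $Ar$ with fewer than $r^{1/2}$ tosses with probability at most $CA^{-2}$. We multiply these bounds over the scales between $s^{2\delta}$ and $s^{1/2-\delta}$. The last box is left before time $s$, outside an event of superpolynomially small probability. For $A$ and $s$ large we get
\[
\PP(T+T'\le s^\delta)\le s^{-1+7\delta}.
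\]
Lemma \ref{smooth} and Step 1 now give
\[
|\partial_\lambda^h\partial_{\lambda'}^hu(g)|\le C\big(s^{-1+7\delta}+s^{-\delta h/2}\big)s^{k(3/4+2\epsilon)}+o(1).
\]
Since $k<4/3$, this tends to zero for small $\delta,\epsilon$ and large $h$. By \eqref{reduce}, $\partial_\lambda\partial_{\lambda'}u=0$.

\emph{Step 3.} On the quotient of $H$ by the lamp subgroup of $\Gamma^{(z')}$, the translation $\tau'=(\tau^2)^{(z')}$ moves points a bounded distance. By $(*)$ and \eqref{reduce}, $\partial_{\tau'}\partial_\lambda u=0$. Exchanging the roles of $z$ and $z'$ and applying this argument to $\partial_{\tau'}u$, we also get $\partial_{(\tau^2)^{(z)}}\partial_{\tau'}u=0$.

Hence for $\gamma\in\Gamma^{(z)}$ the function $\partial_\gamma u$ is invariant under $\Gamma'=\prod_{z'\ne z}\Gamma^{(z')}$. The group $\Gamma'$ is normal and of finite index in the stabilizer of the state $z$. The elements of this stabilizer move the points of $\Gamma'\backslash H$ a bounded distance, because the stabilizers of all states, taken modulo the corresponding products, form finitely many finite groups. By $(*)$ they fix $\partial_\gamma u$.
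\end{proof}

The position satisfies Carne's bound, and each $f_i(X_s)$ is a martingale with bounded increments. Hence for every $\alpha<\infty$,
\begin{equation}\label{moment}
\|W(X_s)\|_{L^\alpha}\lesssim(1+s/N^2)\,W(X_0)\qquad\text{on }S.
\end{equation}

\begin{prop}\label{decomp}
Let $u$ be harmonic on $H$ with $\|u\|\le1$. There are harmonic functions $u_z$ on $S$ and numbers $\Theta_z\ge0$ such that $u(g)-\sum_zu_z(zg)$ is a function of $\chi(g)$, and
\[
|u_z|\lesssim N\Theta_zW^C,\qquad\sum_{z\in\cA}\Theta_z\lesssim N^{k-1}\quad\text{for every bunch }\cA.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the numbers $\Theta_z$.} By Proposition \ref{single}, $\partial_{\gamma^{(z)}}u(g)=\phi_{z,\gamma}(zg)$ for a harmonic function $\phi_{z,\gamma}$ on $S$. Let $\Sigma$ be the transversal for $\Gamma\backslash S$ formed by the states $\sigma_0^j\lambda z'$. Here $j\in\Z$, $z'$ is a marker, and $\lambda$ runs over eight fixed representatives of $\Lambda^0/\Gamma$. With large constants $C_1\ll C_2$, put
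\[
\vartheta_z(p)=\sup_{\gamma\in\Gamma}\frac{|\phi_{z,\gamma}(p)|}{W(\gamma)^{C_1}},\qquad
\Theta_z=N^{-3}\sum_{p\in\Sigma}\frac{\vartheta_z(p)}{(1+|\chi(p)|/N)^{C_2}}.
\]
The cocycle identity for $\phi_{z,\gamma}$ gives $\vartheta_z(\gamma p)\le CW(\gamma)^{C_1}\vartheta_z(p)$.

For $\gamma=\prod_{\cA}\gamma_z^{(z)}$ we have $u(\gamma g)-u(g)=\sum_{\cA}\phi_{z,\gamma_z}(zg)$. Choose nearly optimal $\gamma_z$, and sort them by the sign of $\phi_{z,\gamma_z}(zg)$ and the dyadic size of $W(\gamma_z)$. Lemma \ref{bunch}(ii) gives
\begin{equation}\label{parallel}
\sum_{z\in\cA}\vartheta_z(zg)\lesssim(N+|g|)^k.
\end{equation}

Fix a level $j$. Use Lemma \ref{bunch}(i) with all $\gamma_z$ equal to one of the eight $\lambda$. Follow this element by $a^i$ with $0\le i<2N/q$, which carries the states around the pipe. Then apply a word that sets the level to $j$ at an $a$-fixed position, and finally a bounded word. We obtain $O(N)$ elements $g$, of length $\lesssim N+|j|$. For each $z\in\cA$, the states $zg$ meet every $\Gamma$-orbit of level $j$ whose position is not near.

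There are $O(K)$ other orbits of level $j$. Each marker reaches each of them by a word of length $C(N+|j|)$, and we apply \eqref{parallel} to that marker alone. Since $K^2\le N$, we get
\[
\sum_{z\in\cA}\ \sum_{p\in\Sigma,\ \chi(p)=j}\vartheta_z(p)\lesssim N^{1+k}(1+|j|/N)^C.
\]
Summing over $j$ proves the bound for $\sum_{\cA}\Theta_z$.

\emph{Step 2: a spectral gap.} We have $\Gamma\backslash S=\Omega''\times\Z$, where the second coordinate is $\chi$ and $\Omega''$ is connected with $cN\le|\Omega''|\le CN$. Let $\Pi$ be the average over $\Omega''$. It commutes with $P$, and on functions of $\chi$ the operator $P$ is a lazy simple walk on $\Z$. We claim that
\begin{equation}\label{gap}
\|P^s(I-\Pi)\|_{\ell^2\to\ell^2}\le e^{-cs/N^2}.
\end{equation}
Take the Fourier transform in $\chi$. For $|\xi|\le\pi$ the Dirichlet form becomes a multiple of
\[
\mathcal E_\xi(h)=\|h(\cdot\,t)-h\|_2^2+\|e^{i\xi}h(\cdot\,a)-h\|_2^2.
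\]
If $h$ has mean zero, then $\|h\|_2^2\le CN^2\mathcal E_0(h)\le CN^2(\mathcal E_\xi(h)+\xi^2\|h\|_2^2)$. This suffices for $|\xi|\le c/N$. For any $h$, the oscillation of $|h|$ is at most $(CN\mathcal E_\xi(h))^{1/2}$, and $a$ fixes at least $cN$ points of $\Omega''$. Hence $\|h\|_2^2\le C(N^2+\xi^{-2})\mathcal E_\xi(h)$, which covers the other $\xi$. This proves \eqref{gap}. In particular, for $s_1=\lceil N^2\log^2N\rceil$ the kernel of $P^{s_1}$ on $\Gamma\backslash S$ is at most $CN^{-2}$.

\emph{Step 3: the functions $u_z$.} Define $u_z^0(\gamma p)=\phi_{z,\gamma}(p)$ for $p\in\Sigma$. Then $\partial_\gamma u_z^0=\phi_{z,\gamma}$ on all of $S$, so $\psi=(P-I)u_z^0$ is $\Gamma$-invariant. Both $u_z^0$ and $\psi$ are bounded by $N^C\Theta_zW^C$. Choose a function $\psi_1$ of $\chi$ with $(I-P)\psi_1=\Pi\psi$, and set
\[
u_z=u_z^0+\sum_{s\ge0}P^s(I-\Pi)\psi+\psi_1.
\]
The series converges by \eqref{gap}, and $u_z$ is harmonic of polynomial growth. The function $u(g)-\sum_zu_z(zg)$ is harmonic of polynomial growth on $H/\prod_z\Gamma^{(z)}$. This group is finite-by-$\Z$, so by $(*)$ the function depends only on $\chi$.

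Now apply $P^{s_1}$ to the definition of $u_z$. By \eqref{gap} the series contributes $O(\Theta_zW^C)$. By the kernel bound, \eqref{moment} and the definition of $\Theta_z$, we have $|P^{s_1}u_z^0|\lesssim N\Theta_zW^C$. Thus
\[
|u_z-\Psi(\chi)|\lesssim N\Theta_zW^C,\qquad\text{where }\Psi=P^{s_1}\psi_1.
\]
Since $u_z$ is harmonic, it follows that $|P^s\Psi-\Psi|\lesssim N\Theta_z(1+|\chi|/N)^C$ for $s\le s_1$. So $\Psi^*=s_1^{-1}\sum_{s<s_1}P^s\Psi$ differs from $\Psi$ by at most this amount, and its second differences are smaller by a factor $s_1$. Hence $\Psi$ is affine up to an error $\lesssim N\Theta_z(1+|\chi|/N)^{C}$. Subtracting this affine function of $\chi$ from $u_z$ completes the proof.
\end{proof}

\section{A gradient estimate}\label{s5}

\begin{prop}\label{grad}
Let $u$ be harmonic on $S$ with $|u|\le NW^C$. If the marker $z$ is near, then $|u(zt)-u(z)|\lesssim1/m$. If $z$ lies over the pipe at distance $r\ge n$ from the window, then $|u(zt)-u(z)|\lesssim1/r$.
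\end{prop}

We use three standard facts.
\begin{itemize}
\item[(F1)] In an electrical network, the walk from $x$ hits $A$ before $A'$ with probability at most $\mathcal C(x\leftrightarrow A)\,\mathcal R(x\leftrightarrow A')$. Here $\mathcal C$ and $\mathcal R$ are effective conductance and resistance; see \cite[Chapter 2]{LP}.
\item[(F2)] On a Cayley graph of polynomial growth, a function that is harmonic and bounded by $1$ on a ball of radius $r$ has differences $O(1/r)$ at the center \cite{HSC}. By lifting, the same holds on a $\Z^2$-periodic $F$-set.
\item[(F3)] Consider a network roughly isometric to boundedly many slabs of $(\Z/2n)^{100}$ glued along their faces. It satisfies volume doubling and the Poincar\'e inequality, and hence Gaussian bounds \cite{De}. In particular its spectral gap is at least $cn^{-2}$, its Green function normalized to have mean zero is $O((1+\operatorname{dist})^{-98})$, and its effective resistances are bounded.
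\end{itemize}

\begin{proof}[Proof of Proposition \ref{grad}]
Put $v_i=\partial_{\sigma_i}u$.

\emph{Step 1. We claim that $|v_0|\lesssim W^C$ over the vertices of type $0$ and over both adjacent tanks.}

Use Lemma \ref{smooth} with $s_0=1$ and an independent geometric time of mean $N^2$. We toss at the states with $pa=\sigma_0p$. Such states occur over every loop of type $0$.

For $N^{-2}\le\lambda\le1$, consider the network $Y'$ with two grounds. The first is joined to every vertex by a conductance of order $N^{-2}$. The second is joined to the tossing positions by a conductance of order $\lambda$. For suitable values of these conductances, $\E e^{-\lambda T}$ is the probability of reaching the first ground before the second.

The conductance to the first ground is $O(1/N)$. To see this, use a test function that equals $1$ on the part under consideration and decays linearly along pipes $\pm1$. The resistance to the second ground is $O(\lambda^{-1/2})$. To see this, spread a unit flow along $\lambda^{-1/2}$ vertices of type $0$, using (F3) to reach such a vertex if necessary. By (F1), $\E e^{-\lambda T}\le C/(N\sqrt\lambda)$. Therefore
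\[
\E(1+T)^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty\lambda^{-1/2}\,\E e^{-\lambda(1+T)}\,d\lambda\le\frac{C\log N}{N}.
\]
Lemma \ref{smooth}, H\"older's inequality and \eqref{moment} give the claim. The same holds for $v_1$ with type $1$.

\smallskip
From now on we work over tank $0$, its paths, and the parts of pipes $0$ and $1$ within distance $3N/4$ of the adjacent windows. Only $f_0$ and $f_1$ vary there, and we set the other lamps to $0$. Let $\bar S$ be the quotient of this set of states by $\langle\sigma_0,\sigma_1\rangle$. It consists of $q$ copies of each pipe, path and slab, and the copies of the slabs are joined along their faces. The \emph{closed tank} is obtained by replacing the transpositions at the entrances by the identity. Fact (F3) applies to its image in $\bar S$. A position in the tank is \emph{deep} if it is at distance at least $n/4$ from all entrances. All interpolation zones are deep.

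\emph{Step 2. We claim that there are constants $c_0,c_1$, with $|c_i|\lesssim1$, such that $|v_i-c_i|\lesssim n^{-3}$ at all states with $|f|\le C$ whose position is deep, or is near and of type $i$.}

Start two walks in the closed tank, with lamps of size at most $n^{10}$. By (F3), after $n^3$ steps their images in $\bar S$ can be coupled to agree, up to an exponentially small error. The states then differ by $\sigma_0^i\sigma_1^j$ with $|i|,|j|\le Cn^{10}$. Up to time $n^{60}$ there are at least $n^{50}$ tosses of each kind, again up to an exponentially small error. By Lemma \ref{smooth}, the two laws at time $n^{60}$ are within $Cn^{-15}$ in total variation.

From a deep position, the walk meets an entrance before time $n^{60}$ with probability at most $Cm(n^{-98}+n^{-40})$. By Step 1 and optional stopping, $|v_i-c_i|\lesssim n^{-15}$ at all deep states with $|f|\le n^{10}$, for a suitable $c_i$.

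Now start from a near position of type $i$. Stop when the position becomes deep, or is at distance $n^4$ from the window along the pipe, or at time $n^9$. By (F1), the second alternative has probability $O(n^{-3})$. The expected time until one of the first two alternatives occurs is $O(n^5)$. Indeed, the Green function is $O(n)$ on the $O(n^4)$ points over the pipe and the paths, and by (F3) the expected time spent in the tank is $O(mn^2)$. So the third alternative has probability $O(n^{-4})$. The claim follows by optional stopping and Step 1.

\emph{Step 3. Reduction to a Poisson equation.} The function $u-(c_0f_0+c_1f_1)/q$ is harmonic and has the same differences as $u$ along $t$-edges. Let $U$ be its restriction to the representatives with $0\le f_0,f_1<q$, regarded as a function on $\bar S$. Then $|U|\lesssim N$. By Step 2,
\[
|\Delta U|\lesssim n^{-3}\qquad\text{at near positions.}
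\]
Over pipe $0$ we have $4\Delta U(y,f)=v_0(ya^{-1},f-\sigma_0)-v_0(ya,f)$. Away from the windows the states over a pipe form a $\Z^2$-periodic graph. By Step 1 and (F2),
\[
|\Delta U|\lesssim1/r\qquad\text{over a pipe, at distance }r\ge n\text{ from the window.}
\]

Let $\varrho=\log^2N$. Away from the tank, a ball of radius $\varrho$ in $\bar S$ lies in one of finitely many model graphs: a periodic line, or three periodic rays joined at a finite piece. On a model graph, any net currents along the rays that sum to zero are carried by a harmonic function. Its differences are bounded by a multiple of the largest current. We use the following local statement.

\smallskip
$(**)$ \emph{If $|\Delta U|\le\delta$ on such a ball, then near its center $U$ agrees with the harmonic function carrying the same currents, up to an additive constant and an error $\lesssim\delta+N^{-10}$.}
\smallskip

To prove $(**)$, subtract a solution of the Dirichlet problem with the same Laplacian as $U$, which is $O(\varrho^C\delta)$. Then subtract the model function. The remainder is harmonic and has zero net current through every cross-section. So its energy in a ball is at most $C$ times its energy in a surrounding shell of bounded width. The energy therefore decays exponentially towards the center, which proves $(**)$.

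The coordinate along the pipe, extended as a constant on each attached path, is harmonic by (C1) and is constant on $t$-edges. It is the model function for a current that only runs along the pipe. Consequently \emph{such a current contributes nothing to differences along $t$-edges}. Together with $(**)$, this proves the second assertion of the proposition.

\emph{Step 4. The currents in the paths.} On either side of a window, the net current along the pipe varies by $\lesssim n^{-2}+\sum_{r\le N}1/r\lesssim1$. By $(**)$ and $|U|\lesssim N$, its average over the distances between $N/4$ and $N/2$ is $\lesssim1$. So the currents entering a window from both sides are $\lesssim1$.

Let $J_1,\dots,J_m$ be the currents in the paths attached to one copy of a pipe. Each is constant along its path up to an error $\lesssim Ln^{-3}$. Let $J$ be $1/n$ plus the largest absolute value of such a current, over all copies of both pipes. Conservation of current gives
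\begin{equation}\label{total}
|J_1+\dots+J_m|\lesssim1.
\end{equation}
Inside the window the currents along the pipe are $\lesssim1+mJ$. So the oscillation of $U$ on the window is $\lesssim m^2(1+mJ)$.

Next cut all paths at distance $2\varrho$ from the tank. By $(**)$, the current through each cut edge is $\lesssim J$. Eliminate the remaining stubs by taking the trace of the network on the tank. This adds bounded conductances, and sources of size $\lesssim J$, at each entrance. The entrances lie on two lines, so the sum of $(1+\operatorname{dist})^{-98}$ over them is bounded. By (F3), the oscillation of $U$ on the whole tank is $\lesssim J+n^2\cdot n^{-3}\lesssim J$. The stubs have length $2\varrho$, so the same bound holds when they are included.

All paths are isomorphic. By $(**)$, the drop of $U$ along the $i$th path equals $c'LJ_i$ up to an error $\lesssim1+mJ$, where $c'>0$ does not depend on $i$ or $m$. Comparing two paths, we get
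\[
|J_i-J_{i'}|\lesssim\frac{m^2(1+mJ)}{L}=\frac1{m^2}+\frac Jm.
\]
With \eqref{total} this gives $J\lesssim1/m+J/m$. Since $N$ is a fixed power of $m$ up to a constant factor, $J\lesssim1/m$ for large $m$.

The differences of $U$ along $t$-edges are $\lesssim J$ on the tank and the stubs, by the oscillation bound. They are $\lesssim J$ at all other near positions, by $(**)$ and the last paragraph of Step 3. This proves the first assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Fix a chain $Y$, a radius $R$ and $\eta>0$. The first proposition makes harmonic functions almost invariant under $t$.

\begin{prop}\label{A}
For $\ell=1$ and $m$ large, every harmonic function $u$ on $H$ satisfies $|u(t)-u(e)|\le\eta\|u\|$.
\end{prop}

\begin{proof}
Let $\|u\|\le1$. By Proposition \ref{decomp},
\[
u(t)-u(e)=\sum_z\big(u_z(zt)-u_z(z)\big).
\]
The near markers form boundedly many bunches. So do the markers over each segment of $n$ loops of the pipe. Propositions \ref{decomp} and \ref{grad} give
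\[
|u(t)-u(e)|\lesssim N^{k-1}\Big(\frac1m+\sum_{1\le j\le N}\frac1{jn}\Big)\lesssim\frac{N^{k-1}}m.
\]
Since $N=qm^{1010}$ and $k-1=10^{-4}$, the left side tends to $0$ as $m\to\infty$.
\end{proof}

The second proposition deals with the functions that are exactly invariant.

\begin{prop}\label{B}
For $m=m_0$ and $\ell$ large, every harmonic function $u$ on $H$ with $u(gt)=u(g)$ for all $g$ satisfies $|u(ta)-u(a)|\le\eta\|u\|$.
\end{prop}

\begin{proof}
Let $\|u\|\le1$ and put $w(g)=u(ga)-u(g)$. Harmonicity gives $w(ga)=w(g)$, so $u(ga^j)=u(g)+jw(g)$. Taking $j=|g|+1$, we get
\begin{equation}\label{slope}
|w(g)|\le C(1+|g|)^{k-1}.
\end{equation}
Let $H_0$ be the abelian normal subgroup of $H$ that acts trivially on $Y'$. Let $j_0$ be the order of $a$ on $Y'$, and put $\lambda_g=ga^{j_0}g^{-1}\in H_0$. For $\lambda\in H_0$ we have
\[
u(\lambda_g^j\lambda g)=u(\lambda g)+jj_0w(\lambda g).
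\]
By \eqref{slope}, $u(\lambda_g^j\lambda g)-u(\lambda_g^jg)=O(j^{k-1})$ as $j\to\infty$. Hence $w(\lambda g)=w(g)$.

It follows that $\partial_\lambda u$ is a constant $\Phi(\lambda)$, which is additive in $\lambda$, and that $w(g)=\Phi(\lambda_g)/j_0$. The element $\lambda_g$ adds $j_0\beta'(zg)$ to the lamps of each marker $z$. Extending $\Phi$ linearly, we find linear functionals $\varphi_z$ with
\[
w(g)=\sum_z\varphi_z(\beta'(zg)).
\]
Put $x_z=\varphi_z(\nu)$. The vector $\beta'(zt)-\beta'(z)$ is a bounded multiple of $\nu$. Therefore
\[
|u(ta)-u(a)|=|w(t)-w(e)|\le C\sum_z|x_z|.
\]

There are $O(\ell)$ markers, and $d(z),d(\rho_1z)\le C\ell$ by \eqref{dist}. In each block more than half of the markers have weight $\sigma_0$. Divide the markers into boundedly many sets $\cA$, each containing at least three markers and at most half of one block. By Lemma \ref{cycles}(i), there is $g$ with $|g|\le C\ell^2$ and $\beta'(zg)=\sigma_0$ for all $z\in\cA$.

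Let $\cA'\subset\cA$ have even size. By Lemma \ref{cycles}(ii), the element $\gamma=\prod_{\cA'}\rho_1^{(z)}$ lies in $H$ and has length at most $C\ell^2$. By \eqref{slope},
\[
q\ell\,\Big|\sum_{z\in\cA'}x_z\Big|=|w(\gamma g)-w(g)|\le C\ell^{2(k-1)}.
\]
As $|\cA|\ge3$, these bounds for even subsets imply $\sum_{\cA}|x_z|\le C\ell^{2k-3}$. This tends to $0$ as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\cH_k$]
Start from the chain $Y_0=\Z$ and $R_0=1$. Given $Y_{j-1}$ and $R_{j-1}$, construct $Y_j$ with $R=R_{j-1}$ and $\eta=1/j$. We use Proposition \ref{A} for odd $j$ and Proposition \ref{B} for even $j$. For $R'>0$, let $F_{j,R'}$ be the quotient of $F$ by the relations of $G_{Y_j}$ of length at most $R'$.

We claim that for some $R_j>R_{j-1}$, the inequality of the chosen proposition holds on $F_{j,R_j}$ with $\eta=2/j$. Suppose not. Then there are counterexamples on $F_{j,R'}$ with $R'\to\infty$. We lift them to $F$ and normalize them to have $\|u\|=1$. A pointwise limit is a function on $G_{Y_j}$ that contradicts the proposition. This proves the claim.

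By Lemma \ref{control}, each $F_{j,R_j}$ maps onto $F_{j+1,R_{j+1}}$. Let $G$ be the direct limit. All the relations lie in $\ker\chi$, so $\chi$ is defined on $G$.

If $G$ were finitely presented, it would equal some $F_{j,R_j}$ with $j\ge1$. It would then map onto $G_{Y_j}$, which is not virtually nilpotent. Finitely generated virtually nilpotent groups are finitely presented, so $G$ is not virtually nilpotent.

Let $u\in\cH_k(G)$ and $g\in G$. The function $u(g\,\cdot)$ has finite norm and lifts to every $F_{j,R_j}$. Letting $j\to\infty$ through odd values gives $u(gt)=u(g)$. Since this holds for all $g$, the even values of $j$ give $u(gta)=u(ga)$. So $w(g)=u(ga)-u(g)$ satisfies $w(gt)=w(g)$, and by harmonicity $w(ga)=w(g)$. Thus $w$ is constant and $u=u(e)+w\chi$. Conversely, $1$ and $\chi$ lie in $\cH_1(G)$.
\end{proof}

\section{Appendix: Ancient solutions}

It remains to show that $\cP_k(G)=\cH_k(G)$. The argument of \cite{Hua} needs polynomial volume growth, so we argue directly.

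Let $u\in\cP_k(G)$. Put $Q=I+\Delta$ and $\pi_r(j)=e^{-r}r^j/j!$. We have $|Q^ju(\cdot,s-r)(g)|\le C_{g,s}(1+j+r)^k$. Hence the series
\[
\sum_{j\ge0}\pi_r(j)\,Q^ju(\cdot,s-r)(g)
\]
may be differentiated term by term. By the heat equation it does not depend on $r$, so it equals $u(g,s)$. Applying $\Delta^h$, we get
\[
\partial_s^hu(g,s)=\sum_{j\ge0}\partial_r^h\pi_r(j)\,Q^ju(\cdot,s-r)(g).
\]
The orthogonality of the Charlier polynomials gives $\sum_j(\partial_r^h\pi_r(j))^2/\pi_r(j)=h!\,r^{-h}$. By the Cauchy--Schwarz inequality,
\[
|\partial_s^hu(g,s)|\le C_{g,s,h}\,r^{k-h/2}\qquad\text{for }r\ge1.
\]
Letting $r\to\infty$ with $h=3$ shows that $u(g,\cdot)$ is a polynomial. It is $O(|s|^{k/2})$ with $k<2$, so it is constant. Thus $u$ is harmonic, and the proof of Theorem \ref{main} is complete.

\end{document}
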